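# Optimal exponents for testing triangle-freeness and cycle-freeness of Boolean functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fu and Kleinberg gave a lower bound of $\Omega(\varepsilon^{-6.619})$ queries for testing triangle-freeness over $\mathbb F_2^n$ with one-sided error. We extend this bound to nonadaptive testers with two-sided error and give a matching tester. We show that nonadaptivity is necessary, even in the original statement: an adaptive one-sided tester needs only $O(\varepsilon^{-6.615})$ queries. We also determine the exponent of the canonical tester for $k$-cycles in $\mathbb F_p^n$, for every $k$ and $p$. This is the optimal exponent in the arithmetic $k$-cycle removal lemma, and it answers a question of Fox, Lovász and Sauermann.

## 1. Introduction

Fix a prime $p$ and an integer $k\ge3$. Implied constants may depend on both. Let $G=\mathbb F_p^n$ and $N=|G|$. An *input* consists of $k$ Boolean functions on $G$, identified with their supports $X_1,\dots,X_k$.

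A *cycle* is a tuple in $X_1\times\dots\times X_k$ with sum zero, and a *triangle* is a cycle with $k=3$. The *cycle density* is the number of cycles divided by $N^{k-1}$. A *matching* is a family of cycles any two of which differ in every coordinate. The input is *$\varepsilon$-far* if at least $\varepsilon N$ deletions are needed to destroy all cycles. In that case any maximal matching has size at least $\varepsilon N/k$.

A *tester* queries function values. It accepts cycle-free inputs and rejects $\varepsilon$-far inputs, each with probability at least $2/3$. It is *one-sided* if it always accepts cycle-free inputs, and *nonadaptive* if its queries do not depend on earlier answers. The *canonical tester* checks independent uniform zero-sum tuples. Query complexities are worst case over $n$.

Put $\varphi(\tau)=1+\tau+\dots+\tau^{p-1}$, and define $c_k=c_{p,k}\in(0,1)$ and $C_{p,k}$ by
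$$p^{1-c_k}=\min_{0<\tau\le1}\frac{\varphi(\tau)}{\tau^{(p-1)/k}},\qquad C_{p,k}=1+\frac{k-2}{c_k}.$$
Write $C=C_{2,3}=1+(5/3-\log_23)^{-1}=13.2392\ldots$

### Previous results

Improving on Bhattacharyya and Xie [BX], the main theorem of Fu and Kleinberg [FK] makes two assertions about triangles over $\mathbb F_2$:

- **(I)** The canonical tester needs $\Omega(\varepsilon^{-13.239})$ queries.
- **(II)** Any one-sided tester needs $\Omega(\varepsilon^{-6.619})$ queries.

Building on the solution of the cap set problem [CLP, EG, BCC] and on [KSS], Fox and Lovász [FL] proved that the canonical exponent for triangles is exactly $C_{p,3}$. Thus (I) is essentially tight. To our knowledge, their $O(\varepsilon^{-C})$ is the best published upper bound for any tester, and no superlinear lower bound was known for two-sided error.

Haviv and Xie [HX] and Lovász and Sauermann [LS] extended (I) to $k$-cycles, showing that the canonical exponent is at least $C_{p,k}$. Fox, Lovász and Sauermann [FLS] proved that it is at most $1+(k-2)/c_{p,3}$. Both [FLS] and [LS] ask for its true value.

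### New results

**Theorem 1.** For triangles over $\mathbb F_2$:

1. Every nonadaptive tester, even with two-sided error, needs $\varepsilon^{-C/2+o(1)}$ queries, where $C/2=6.6196\ldots$
2. There is a nonadaptive one-sided tester with $O(\varepsilon^{-C/2})$ queries.

Part 1 holds for all $p$ and $k$, with exponent $C_{p,k}/(k-1)$.

**Theorem 2.** Triangle-freeness over $\mathbb F_2$ has an adaptive one-sided tester with $O(\varepsilon^{-6.615})$ queries.

Theorem 2 corrects the literature. Assertion (II) was deduced from (I) using a theorem of [BX], which says that the canonical tester is at most quadratically worse than any one-sided tester, adaptive or not. By Theorem 2, both that theorem and (II) fail for adaptive testers. The underlying reason is that a random change of basis hides the triangles from a fixed query set, whereas an adaptive tester can learn about the basis. So Theorem 1 strengthens the valid form of (II), its exponent is optimal, and its nonadaptivity hypothesis cannot be removed.

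Both theorems also hold for a single function $f$ on $\mathbb F_2^n$. For the upper bounds, test the triple $(f,f,f)$. For the lower bound, use Xie's reduction [FK, Lemma 1].

**Theorem 3.** For every prime $p$ and every $k\ge3$, an input with a matching of size at least $\varepsilon N$ has cycle density at least $\varepsilon^{C_{p,k}}$.

Hence, if the cycle density is below $\varepsilon^{C_{p,k}}$, deleting fewer than $\varepsilon N$ points from each $X_i$ destroys all cycles. With the known lower bound, this shows that the optimal exponent, for both the removal lemma and the canonical tester, is exactly $C_{p,k}$. The result is new for every $k\ge4$. For $4$-cycles over $\mathbb F_2$, it lowers the exponent from $25.47\ldots$ to $11.59\ldots$

### The construction we use

A *$w$-colored sum-free set* is a family of tuples $(z^j_1,\dots,z^j_w)$ such that $z_1^{j_1}+\dots+z_w^{j_w}=0$ if and only if $j_1=\dots=j_w$. For each $i$, the elements $z_i^j$ are then distinct.

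**Theorem LS** [LS, Theorem 1.3]. For fixed $p$ and $w\ge3$, the space $\mathbb F_p^r$ contains a $w$-colored sum-free set of size at least $p^{(1-c_w)r-O(\sqrt r)}$.

This is the only nonelementary result we assume. Besides giving the hard inputs for Theorem 1, it is used inside the proof of Theorem 3. There we hash into these sets, in the spirit of Coppersmith and Winograd [CW], to isolate a cycle.

## 2. Two tools

### An inequality for unique representations

Our first tool is a probabilistic form of the polynomial method of [CLP, EG]. For an event $E$ and finitely valued random variables $x$ and $Y$, let
$$\operatorname{guess}_E(x\mid Y)=\sum_y\max_z\Pr[E,\ x=z,\ Y=y].$$
This is the best probability that $E$ holds and $x$ is guessed correctly from $Y$. It cannot increase when $Y$ is replaced by a function of $Y$.

**Lemma 4.** Let $Y_2,\dots,Y_k\subseteq G$ be random sets lying in cosets of a common, possibly random, subspace of dimension $d$. Let $e_i\in Y_i$ be random points, and put $e_1=-(e_2+\dots+e_k)$. Let $E$ be an event on which $(e_2,\dots,e_k)$ is the only tuple in $Y_2\times\dots\times Y_k$ with sum $-e_1$. Suppose that
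$$\operatorname{guess}_E(e_1\mid Y_2,\dots,Y_k)\le\gamma_1,\qquad \operatorname{guess}_E(e_i\mid Y_i)\le\gamma_i\quad(i\ge2).$$
Then, for $0<\tau\le1$ and positive $\theta_1,\dots,\theta_k$ with sum $1$,
$$\Pr[E]\,\tau^{(p-1)d}\le2^{k-1}\prod_{i=1}^k\Big(\gamma_i\,\varphi(\tau^{1/\theta_i})^d\Big)^{\theta_i}.$$

*Proof.* Let $\operatorname{sep}(Z,x)$ be the least degree of a polynomial that is nonzero at $x$ and vanishes on $Z\setminus\{x\}$. It can be computed inside any affine subspace containing $Z\cup\{x\}$. We need two facts.

**(a)** If $Z$ lies in a $d$-dimensional affine subspace and $0<\lambda\le1$, then $\sum_{x\in Z}\lambda^{\operatorname{sep}(Z,x)}\le\varphi(\lambda)^d$.

Indeed, the separating polynomials of distinct points of $Z$ are linearly independent as functions. So the number of $x\in Z$ with $\operatorname{sep}(Z,x)\le s$ is at most the number of monomials in $d$ variables with degree at most $s$ and all exponents below $p$. Multiply by $(1-\lambda)\lambda^s$ and sum over $s\ge0$. The case $\lambda=1$ is trivial.

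**(b)** If $Z_1,\dots,Z_k$ lie in cosets of a $d$-dimensional subspace and $e$ is their only cycle, then $\sum_i\operatorname{sep}(Z_i,e_i)\le(p-1)d$.

To see this, translate so that $e_i=0$ and $Z_i\subseteq\mathbb F_p^d$. By linear duality there are functions $u_i:Z_i\to\mathbb F_p$ with $u_i(0)=1$ that are orthogonal to all polynomials of degree less than $\operatorname{sep}(Z_i,0)$. The polynomial
$$P(x_1,\dots,x_k)=\prod_{j=1}^d\big(1-(x_{1j}+\dots+x_{kj})^{p-1}\big)$$
is the indicator of zero-sum tuples, so $\sum_{x\in\prod Z_i}P(x)\prod_iu_i(x_i)=1$. Some monomial of $P$ therefore has degree at least $\operatorname{sep}(Z_i,0)$ in $x_i$ for every $i$. Since $\deg P=(p-1)d$, this proves (b).

Now choose uniformly random subsets $H_2,\dots,H_k\subseteq G$, independently of each other and of everything else. Put $Z_i=Y_i\cap H_i$ for $i\ge2$. Let $Z_1$ be the set of $x$ such that $-x$ has exactly one representation $y_2+\dots+y_k$ with $y_i\in Y_i$, and this representation has $y_i\notin H_i$ for all $i$.

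Let $E'$ be the event that $E$ holds and $e_i\notin H_i$ for all $i\ge2$. Then $\Pr[E']=2^{1-k}\Pr[E]$. On $E'$, the tuple $e$ is a cycle in $Z_1\times\prod_{i\ge2}(Z_i\cup\{e_i\})$. It is the only one: by the definition of $Z_1$, the $i$th coordinate of any such cycle avoids $H_i$, so it equals $e_i$. Thus the numbers $s_i=\operatorname{sep}(Z_i,e_i)$ satisfy $\sum_is_i\le(p-1)d$ on $E'$, by (b).

Put $\tau_i=\tau^{1/\theta_i}$. Given the $H_i$, the set $Z_1$ is a function of $(Y_2,\dots,Y_k)$, and $Z_i$ is a function of $Y_i$ for $i\ge2$. So (a) gives, for every $i$,
$$\mathbb E\big[1_E\,1_{e_i\in Z_i}\,\tau_i^{s_i}\big]\le\gamma_i\varphi(\tau_i)^d.$$
The left side is at least $\mathbb E[1_{E'}\tau_i^{s_i}]$. For $i=1$ this holds because $e_1\in Z_1$ on $E'$. For $i\ge2$ it holds because toggling the membership of $e_i$ in $H_i$ preserves the distribution and does not change $s_i$. Hölder's inequality now gives
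$$\Pr[E']\,\tau^{(p-1)d}\le\mathbb E\Big[1_{E'}\prod_i(\tau_i^{s_i})^{\theta_i}\Big]\le\prod_i\big(\gamma_i\varphi(\tau_i)^d\big)^{\theta_i}.\qquad\square$$

### Symmetrization

Call an input *symmetric* if it has a cycle and some group of linear automorphisms of $G$ has each $X_i$ as an orbit. Let $\Lambda(f_1,\dots,f_k)$ be the average of $\prod_if_i(x_i)$ over all zero-sum tuples. The next lemma is a variant of the tensor power trick used in [FL, FLS].

**Lemma 5.** Let $e^1,\dots,e^m\in G^k$ be zero-sum tuples. Put
$$f_i(x)=\frac Nm\,\big|\{j:e_i^j=x\}\big|,\qquad\alpha_i=\prod_{j=1}^mf_i(e_i^j)^{-1/m}.$$
For each multiple $\ell$ of $m$ there is a symmetric input in $G^\ell$ with the following properties. Its $i$th set has density $(\alpha_i+o(1))^\ell$ as $\ell\to\infty$. Its cycle density is at most $\big(\Lambda(f_1,\dots,f_k)\prod_i\alpha_i\big)^\ell$. If the $e^j$ form a matching, its $k$ sets have equal size.

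*Proof.* Concatenate $\ell/m$ copies of each $e^j$ to get a zero-sum tuple in $G^\ell$. Let $X_i'$ be the orbit of its $i$th coordinate under permutations of the $\ell$ blocks. The size of $X_i'$ is a multinomial coefficient, which is independent of $i$ in the case of a matching. Stirling's formula gives the stated density. Since $f_i^{\otimes\ell}=\alpha_i^{-\ell}$ on $X_i'$, we have $1_{X_i'}\le\alpha_i^\ell f_i^{\otimes\ell}$. This gives the bound on the cycle density. $\square$

## 3. The optimal removal lemma: proof of Theorem 3

Fox and Lovász isolate triangles by restricting to a random subspace. As [FLS] explain, this fails for $k\ge4$, because two cycles can share several points or satisfy other linear relations. We use those relations to choose further hash functions.

### Isolation

Let $I=\{2,\dots,k\}$. For $u\in\mathbb F_p^I$ and $e\in G^I$, write $u\cdot e=\sum_iu_ie_i\in G$. Let $\mathbf 1\in\mathbb F_p^I$ be the all-ones vector.

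A *schedule* is a sequence $\sigma=(a_t,r_t)_{t=1}^T$, where $a_t\in\mathbb F_p^I$ has support $W_t$ of size at least $2$, and $r_t\ge0$ is real. Its *cost* is
$$\operatorname{cost}(\sigma)=\sum_tr_t(|W_t|-1).$$
When the $r_t$ are integers, let $L_t:G\to\mathbb F_p^{r_t}$ be independent uniform linear maps. A point $e$ of a set $S\subseteq G^I$ is *isolated in $S$* if, for every $e'\in S\setminus\{e\}$, there is a $t$ with
$$a_t\cdot e'=a_t\cdot e\quad\text{and}\quad L_te'_i\ne L_te_i\ \text{ for some }i\in W_t.\tag{1}$$

**Lemma 6.** Let $S\subseteq G^I$ be nonempty, with $\mathbf 1\cdot e$ constant on $S$. There is a schedule $\sigma$, with $T\le k-2$ and positive integers $r_t=O(n)$, for which $\Omega(n^{-k}p^{\operatorname{cost}(\sigma)})$ points of $S$ are each isolated with probability at least $1/2$.

*Proof.* We use minimum-volume covers, much as one uses Hausdorff content to extract non-concentrated families of balls.

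For a subspace $V\le\mathbb F_p^I$, a *$V$-fiber* is an equivalence class in $G^I$ of the relation "$u\cdot e=u\cdot e'$ for all $u\in V$". For $W\subseteq I$, put
$$\operatorname{rk}_V(W)=|W|-\dim(V\cap\mathbb F_p^W).$$
Given a schedule $\sigma=(a_s,\rho_s)_s$, assign to every $V$-fiber the *volume*
$$\operatorname{vol}_\sigma(V)=p^{\sum_s\rho_s\operatorname{rk}_V(W_s)}\ge1.$$
The $\mathbb F_p^I$-fibers are single points and have volume $1$.

**Step 1: a tree of covers.** A node is a triple $(S',U,\sigma)$, where $U$ is a subspace containing $\mathbf 1$, and $S'\subseteq S$ is nonempty and lies in one $U$-fiber. A *cover* of the node is a family of fibers, for possibly different subspaces $V\supseteq U$, whose union contains $S'$. We maintain the invariant
$$\text{every cover has total volume at least }\operatorname{vol}_\sigma(U).\tag{2}$$
The root is $(S,\langle\mathbf 1\rangle,\emptyset)$, which satisfies (2). Nodes with $U=\mathbb F_p^I$ are leaves.

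At any other node, let $P\ne\emptyset$ be the set of indices whose unit vectors are not in $U$. The indicator vector of $P$ lies in $U$. Choose a nonzero $a\in U$ with inclusion-minimal support $W\subseteq P$. Then $|W|\ge2$ and $U\cap\mathbb F_p^W=\langle a\rangle$, so $\operatorname{rk}_U(W)=|W|-1$. At the root, $W=I$.

Let $\sigma_\rho$ be $\sigma$ followed by $(a,\rho)$. Let $v(\rho)$ be the least total $\sigma_\rho$-volume of a cover that uses only subspaces $V\supsetneq U$. The function $v$ is continuous, and $v(0)\ge\operatorname{vol}_\sigma(U)$ by (2). Covering by points shows that $v(\rho)\le|S|$. Hence some $\rho\in[0,\log_p|S|]$ satisfies
$$v(\rho)=\operatorname{vol}_{\sigma_\rho}(U)=\operatorname{vol}_\sigma(U)\,p^{\rho(|W|-1)}.\tag{3}$$
Fix this $\rho$ and a cover $\mathcal F$ attaining $v(\rho)$. By (3), $\mathcal F$ has minimum $\sigma_\rho$-volume among all covers, including those that use a $U$-fiber.

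For each $V$-fiber $A\in\mathcal F$, create a child $(S_A,V,\sigma_\rho)$, where $S_A$ consists of the points of $S'$ that lie in no other member of $\mathcal F$. Any cover of this child could replace $A$ in $\mathcal F$. So $S_A$ is nonempty and the child satisfies (2). Similarly, for every $V'$-fiber $B$ with $V'\supseteq U$, minimality gives
$$\sum_{A\in\mathcal F,\ A\subseteq B}\operatorname{vol}_{\sigma_\rho}(A)\le\operatorname{vol}_{\sigma_\rho}(B).\tag{4}$$

**Step 2: counting leaves.** The dimension of $U$ increases at each step, so the depth is at most $k-2$. Siblings have disjoint sets, so the leaves correspond to distinct points of $S$.

Give each node the weight $\operatorname{vol}_\sigma(U)p^{-\operatorname{cost}(\sigma)}$. By (3), the weights of a node's children add up to its own weight. Therefore
$$\sum_{\text{leaves}}p^{-\operatorname{cost}(\sigma)}=1.$$
At each leaf, round every $\rho_s$ to $r_s=\lceil\rho_s\rceil+K$, where the integer constant $K=K(p,k)\ge1$ is chosen below. This changes the cost by $O(1)$, and there are only $O(n^k)$ possible rounded schedules. So some rounded schedule $\sigma$ is shared by $\Omega(n^{-k}p^{\operatorname{cost}(\sigma)})$ leaves. It remains to show that the point at each leaf is isolated by its rounded schedule with probability at least $1/2$.

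**Step 3: isolation.** Let $S=S_0\supseteq\dots\supseteq S_T=\{e\}$ and $U_0\subset\dots\subset U_T$ be the sets and subspaces on the path to a leaf. Fix $t\in\{1,\dots,T\}$. Let $\mathcal F$ be the cover used at step $t$, and measure volumes using the unrounded schedule through step $t$. Say that $e'$ *collides* if $L_se_i'=L_se_i$ for all $s\le t$ and all $i\in W_s$.

Every point of $S_{t-1}\setminus S_t$ lies in a member of $\mathcal F$ that does not contain $e$. Let $A$ be such a member, say a $V$-fiber. The linear map
$$h:V\to G,\qquad h(u)=u\cdot(e'-e),$$
is the same for all $e'\in A$. Its kernel $V'$ satisfies $U_{t-1}\subseteq V'\subsetneq V$, and $A$ is contained in the $V'$-fiber $B$ through $e$.

If any point of $A$ collides, then for each $s\le t$ the map $L_s$ vanishes on $h(V\cap\mathbb F_p^{W_s})$. This space has dimension $\operatorname{rk}_{V'}(W_s)-\operatorname{rk}_V(W_s)$. The dimension is positive for $s=1$, because $W_1=I$. So the probability that some point of $A$ collides is at most
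$$\prod_{s\le t}p^{-r_s(\operatorname{rk}_{V'}(W_s)-\operatorname{rk}_V(W_s))}\le p^{-K}\,\frac{\operatorname{vol}(A)}{\operatorname{vol}(B)}.$$
By (4), these bounds sum to at most $p^{-K}$ over all $A$ with a given kernel $V'$. There are $O(1)$ choices of $t$ and $V'$, so for large $K$ the total is at most $1/2$.

Suppose none of these events occurs. Any $e'\in S\setminus\{e\}$ lies in some $S_{t-1}\setminus S_t$, and then $L_se_i'\ne L_se_i$ for some $s\le t$ and $i\in W_s$. Also $a_s\in U_{s-1}\subseteq U_{t-1}$, so $a_s\cdot e'=a_s\cdot e$. This is (1). $\square$

### The symmetric case

We first note that
$$\frac{wc_w}{w-2}\le\frac{kc_k}{k-2}\qquad(3\le w\le k).\tag{5}$$
Indeed, $wc_w=\max_{0<\tau\le1}\big[w(1-\log_p\varphi(\tau))+(p-1)\log_p\tau\big]$ is a convex function of real $w\ge2$. It vanishes at $w=2$, because $\varphi(\tau)\ge p\tau^{(p-1)/2}$ by AM–GM, with equality at $\tau=1$.

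**Proposition 7.** A symmetric input with all $|X_i|=\varepsilon N$ and cycle density $\delta$ satisfies
$$\varepsilon\le p^{O(\sqrt n)}(\delta/\varepsilon)^{c_k/(k-2)}.$$

*Proof.* Put $m=\varepsilon N$. For $x\in X_1$, let $S_x\subseteq G^I$ be the set of tuples that complete $x$ to a cycle. Apply Lemma 6 to one set $S_x$, obtaining a schedule $\sigma$.

Let $\mathcal E$ be the set of cycles $e$ for which $(e_2,\dots,e_k)$ is isolated in $S_{e_1}$ with probability at least $1/2$. Linear automorphisms of $G$ preserve the distribution of the $L_t$, so $\mathcal E$ is invariant under the symmetry group. Consequently a uniform $e\in\mathcal E$ has each $e_i$ uniform on $X_i$, and
$$\Omega\big(n^{-k}mp^{\operatorname{cost}(\sigma)}\big)\le|\mathcal E|\le\delta N^{k-1}.\tag{6}$$

Let $w_t=|W_t|+1\in[3,k]$. By Theorem LS, there is a $w_t$-colored sum-free set $(z_{t,i}^j)$ in $\mathbb F_p^{r_t}$, with colors $i\in\{1\}\cup W_t$ and indices $j\in[J_t]$, such that
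$$\beta_t:=J_tp^{-r_t}\ge p^{-c_{w_t}r_t-O(\sqrt n)}.$$
Choose $e\in\mathcal E$, the maps $L=(L_t)$, and indices $j_t\in[J_t]$ independently and uniformly. Define
$$b_{t,i}=z_{t,i}^{j_t}-a_{t,i}L_te_i\qquad(i\in W_t),$$
and, for $i\in I$,
$$Y_i=\big\{y\in X_i:\ a_{t,i}L_ty+b_{t,i}\in\{z_{t,i}^j:j\in[J_t]\}\text{ for all $t$ with }i\in W_t\big\}.$$
Then $e_i\in Y_i$. Let $E$ be the event that $(e_2,\dots,e_k)$ is isolated in $S_{e_1}$, so that $\Pr[E]\ge1/2$. We check the hypotheses of Lemma 4.

*Uniqueness.* Suppose $E$ holds and a different tuple $e'\in\prod_{i\in I}Y_i$ has sum $-e_1$. Take $t$ as in (1). Since $a_t\cdot e'=a_t\cdot e$,
$$z_{t,1}^{j_t}+\sum_{i\in W_t}\big(a_{t,i}L_te_i'+b_{t,i}\big)=0.$$
The sum-free property forces the $i$th summand to equal $z_{t,i}^{j_t}$. Thus $L_te_i'=L_te_i$ for all $i\in W_t$, contradicting (1).

*Guessing $e_i$ for $i\ge2$.* The set $Y_i$ is a function of $L$ and $b_i=(b_{t,i})_{t:\,i\in W_t}$. Given $L$, each value of $(e_i,b_i)$ has probability at most $m^{-1}\prod_{t:\,i\in W_t}J_t^{-1}$. The vector $b_i$ takes at most $\prod_{t:\,i\in W_t}p^{r_t}$ values. So we may take
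$$\gamma_i=m^{-1}\prod_{t:\,i\in W_t}\beta_t^{-1}.$$

*Guessing $e_1$.* All the $Y_i$ are functions of $L$ and $b=(b_{t,i})$. By uniqueness, at most one $e$ is compatible with $E$ and with given values of $L$, $b$ and $e_1$. Given $L$, each value of $(e,b)$ has probability at most $|\mathcal E|^{-1}\prod_tJ_t^{-1}$. The vector $b$ takes at most $\prod_tp^{r_t|W_t|}$ values. So by (6) we may take
$$\gamma_1=\frac{p^{\operatorname{cost}(\sigma)}}{|\mathcal E|}\prod_t\beta_t^{-1}=O(n^k)\,m^{-1}\prod_t\beta_t^{-1}.$$

Apply Lemma 4 with $d=n$, with all $\theta_i=1/k$, and with $\tau^k$ equal to the minimizer in the definition of $c_k$. Using (5), we obtain
$$m\le O(n)\,N^{1-c_k}\prod_t\beta_t^{-w_t/k}\le p^{O(\sqrt n)}N^{1-c_k}\big(p^{\operatorname{cost}(\sigma)}\big)^{c_k/(k-2)}.$$
By (6), $p^{\operatorname{cost}(\sigma)}=O(n^k)(\delta/\varepsilon)N^{k-2}$. Substitute this and divide by $N$. $\square$

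**Proof of Theorem 3.** After increasing $\varepsilon$, we may assume that the matching has size exactly $\varepsilon N$. Let $\delta$ be the cycle density of the input. Apply Lemma 5 to the matching. Here every $\alpha_i=\varepsilon$, and $\varepsilon^k\Lambda(f_1,\dots,f_k)\le\delta$.

Apply Proposition 7 to the resulting input in $G^\ell$, take $\ell$th roots, and let $\ell\to\infty$. This gives $\varepsilon\le(\delta/\varepsilon)^{c_k/(k-2)}$, that is, $\delta\ge\varepsilon^{C_{p,k}}$. $\square$

## 4. Nonadaptive testers: proof of Theorem 1

### The lower bound

Let $\varepsilon$ be small. By Theorem LS, for some $d=(1/c_k-o(1))\log_p(1/\varepsilon)$ there is a $k$-colored sum-free set $(z_i^j)$ in $\mathbb F_p^d$ of size $m=\lceil2^k\varepsilon p^d\rceil$. Note that $m\to\infty$ as $\varepsilon\to0$.

We may assume that, for each $j$, every linear relation among $z_1^j,\dots,z_k^j$ is a multiple of $\sum_iz_i^j=0$. To arrange this, reserve $k-1$ of the $d$ coordinates. In them, give color $i<k$ the $i$th unit vector, and give color $k$ minus the sum of these vectors.

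Let $n$ be large and let $L:G\to\mathbb F_p^d$ be a uniform linear map. Independently for each $j$, choose $\omega^j\in\{0,1\}^k$ uniformly subject to a parity condition: the number of zeros is odd in the YES distribution and even in the NO distribution. Set
$$X_i=L^{-1}\{z_i^j:\omega_i^j=1\}.$$

A YES input is cycle-free. For a NO input, with probability $1-o(1)$, the map $L$ is onto and at least $2^{-k}m$ of the $\omega^j$ are all ones. Each such $j$ gives $k$ full cosets of $\ker L$. A point of these cosets lies in a $p^{d-n}$ fraction of their cycles, so destroying those cycles takes at least $p^{n-d}$ deletions. The input is therefore $\varepsilon$-far.

Fix a set of $q$ queries. Under either distribution, any $k-1$ bits of $\omega^j$ are uniform and independent. So, given $L$, the two distributions of answers coincide unless there are queried points $x_1,\dots,x_k$ and an index $j$ with $Lx_i=z_i^j$ for all $i$.

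Such points must either be linearly independent, or have rank $k-1$ and sum zero. There are at most $q^k$ tuples of the first kind and $q^{k-1}$ of the second. The total variation distance between the answer distributions is thus at most
$$q^kmp^{-dk}+q^{k-1}mp^{-d(k-1)}.$$
This is at most $0.02$ when
$$q\le\tfrac1{10}\,p^dm^{-1/(k-1)}=\varepsilon^{-C_{p,k}/(k-1)+o(1)}.$$
A tester must distinguish the two distributions with advantage at least $1/3-o(1)$. Averaging over its random choices proves part 1. $\square$

### The upper bound

From now on $p=2$ and $k=3$. We analyze the subspace sampling of [FL] by a second moment argument. We allow unequal sizes, which Section 5 needs.

**Lemma 8.** There is an absolute constant $K$ with the following property. Suppose $(X_1,X_2,X_3)$ has a matching of size at least $\varepsilon N$. Let $V'\le V$ be $\mathbb F_2$-spaces of sizes $q'$ and $q$, with $q'\ge K/\varepsilon$ and $qq'\ge K\varepsilon^{-C}$. Choose $a,b\in G$ and a linear map $A:V\to G$ independently and uniformly. Then, with probability at least $0.98$, the input
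$$\{u\in V:a+Au\in X_1\},\quad\{v\in V:b+Av\in X_2\},\quad\{w\in V':a+b+Aw\in X_3\}$$
has a nonempty matching of size $\Omega(\min\{\varepsilon q',\ \varepsilon^Cqq'\})$.

*Proof.* Put $\delta=(\varepsilon/2)^C$. Replacing each $X_i$ by $X_i\times\mathbb F_2^s$ changes neither the hypothesis nor the distribution of the sampled input. So assume $N\ge\varepsilon/\delta$, and put $\Delta=\lceil6\delta N/\varepsilon\rceil\le7\delta N/\varepsilon$.

We greedily build a family $\mathcal T$ of at least $\delta N^2$ triangles in which each point of each $X_i$ has degree at most $\Delta$. While $|\mathcal T|<\delta N^2$, at most $3|\mathcal T|/\Delta\le\varepsilon N/2$ points have degree $\Delta$. A matching of size at least $\varepsilon N/2$ avoids these points. By Theorem 3 (in this case due to [FL]), at least $\delta N^2$ triangles avoid them, so a new one can be added.

Let $T$ count the zero-sum triples $(u,v,w)\in V\times V\times V'$ whose image $(a+Au,\ b+Av,\ a+b+Aw)$ lies in $\mathcal T$. Let $P$ count the ordered pairs of distinct such triples that share a coordinate. Each image is a uniform zero-sum triple, so $M:=\mathbb ET\ge qq'\delta$.

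If two triples share no coordinate, their differences in the first two coordinates are nonzero and distinct. These differences are then linearly independent over $\mathbb F_2$, so the two images are independent.

If two triples share exactly one coordinate, then given the first image, the second is uniform among the $N$ zero-sum triples through the shared point. Each triple meets at most $3q$ others. Hence
$$\mathbb EP\le\frac{3q\Delta}N\,M\le\frac{21M^2}{\varepsilon q'},\qquad\operatorname{Var}T\le M+\mathbb EP\le\frac{2^C+21}K\,M^2.$$
For large $K$, the inequalities of Chebyshev and Markov give $T\ge M/2$ and $P\le2100M^2/(\varepsilon q')$ with probability at least $0.98$. Turán's theorem then gives a matching of size at least $T^2/(T+P)=\Omega(\min\{M,\varepsilon q'\})$. $\square$

For part 2 of Theorem 1, apply Lemma 8 with $\varepsilon/3$ in place of $\varepsilon$ and with $q=q'=\Theta(\varepsilon^{-C/2})$. Query all $3q$ sampled points, and reject if they contain a triangle. $\square$

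## 5. An adaptive tester: proof of Theorem 2

The tester first learns a sparse set that contains two vertices of many triangles, and then skips queries outside that set. The set is sparse because of the following asymmetric removal lemma.

**Lemma 9.** Consider $\mu N$ zero-sum triples in $\mathbb F_2^n$ whose first coordinates are distinct and whose second coordinates are distinct. Define $f_1,f_2,f_3$ as in Lemma 5, and suppose that $f_3\le1/\eta$. Then
$$\mu^{23.3}\,\eta^{0.3}\le\Lambda(f_1,f_2,f_3)^{0.7}.$$

*Proof.* We first show that a symmetric input with set densities $\alpha_1,\alpha_2,\alpha_3$ and triangle density $\delta$ satisfies
$$\alpha_1^{12}\alpha_2^{12}\alpha_3=O\big((\delta/\alpha_1)^{0.7}\big).\tag{7}$$
Each point of $X_1$ lies in $D=\delta N/\alpha_1$ triangles. Let $q=2^d$ be the largest power of two that is at most $\max\{1,N/(2D)\}$. Then $q\ge N/(4D)$.

Choose a uniform triangle $e$ and, independently, a uniform $d$-dimensional subspace $U$. Put $Y_i=X_i\cap(e_i+U)$ for $i=2,3$. Any other triangle through $e_1$ has the form $(e_1,e_2+h,e_3+h)$ with $h\ne0$, and it survives only if $h\in U$. So the event $E$ that none survives has probability at least $1-D(q-1)/(N-1)\ge1/2$.

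There are $N/q$ cosets of $U$. Also, on $E$, the point $e_1$ and the two cosets determine $e$. In Lemma 4 we may therefore take
$$\gamma_i=\frac1{\alpha_iq}\quad(i=2,3),\qquad\gamma_1=\frac{(N/q)^2}{\alpha_1ND}\le\frac4{\alpha_1q}.$$
Use $\theta=(12,12,1)/25$ and $\tau=(5/6)^{12/25}$, and raise the conclusion to the power $25$. This gives $\alpha_1^{12}\alpha_2^{12}\alpha_3=O(\lambda^d)$, where
$$\lambda=\Big(\frac{121}{120}\Big)^{12}\,\frac{1+(5/6)^{12}}2=0.6143\ldots<0.6155\ldots=2^{-0.7}.$$
Since $2^{-d}\le4\delta/\alpha_1$, this proves (7).

Now apply Lemma 5 to the given triples. There $\alpha_1=\alpha_2=\mu$ and $\alpha_3\ge\eta$. Using (7) in $G^\ell$, taking $\ell$th roots and letting $\ell\to\infty$ gives
$$\mu^{24}\alpha_3\le\big(\Lambda(f_1,f_2,f_3)\,\mu\,\alpha_3\big)^{0.7}.$$
The lemma follows. $\square$

We now describe the tester. It rejects only when it has found a triangle, so it is one-sided. Assume that $\varepsilon$ is small and the input is $\varepsilon$-far.

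**Step 1: reduce the dimension.** Apply Lemma 8 with $q=q'=\Theta(\varepsilon^{-C})$. This step makes no queries. From now on we work with the sampled input, each query to which costs one original query, and $G,N,n,X_i$ refer to that input.

We have $n=O(\log(1/\varepsilon))$. With probability at least $0.98$, there is a matching $\mathcal M$ of size at least $4\eta N$, where $\eta=\Theta(\varepsilon)$ is fixed in advance and $\eta N$ is a positive integer.

**Step 2: run the canonical tester** for $O(\eta^{-4})$ rounds. If the triangle density exceeds $\eta^4$, this finds a triangle with probability at least $0.98$. So assume that the density is at most $\eta^4$.

**Step 3: estimate the Fourier coefficients.** Let $\xi=\eta^{3.3}$. Using $O(n\xi^{-2})$ uniform queries, estimate all the coefficients $\widehat{1_{X_i}}(y)=\mathbb E_x\,1_{X_i}(x)(-1)^{x\cdot y}$. By Hoeffding's inequality and a union bound, all the estimates are within $\xi$ with probability at least $0.98$.

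Call a triple of subsets of $G$ a *candidate* if its triangle density is at most $\eta^4$ and all its Fourier coefficients are within $\xi$ of the estimates. When the estimates are accurate, the input is a candidate.

**Step 4: compute a sparse set.** This step makes no queries. For each pair $\{i,j\}\subset\{1,2,3\}$, choose a maximal sequence of matchings $M_1,\dots,M_R$ such that:

- each $M_r$ has size $\eta N$ and is a matching of some candidate $(X_1^r,X_2^r,X_3^r)$;
- the $i$th coordinates of all $R\eta N$ triangles are distinct, and so are the $j$th coordinates.

Let $B\subseteq G$ be the union, over the three pairs, of these $i$th and $j$th coordinates.

*Claim.* $|B|=O(\eta^{0.011}N)$.

By symmetry, consider the pair $\{1,2\}$, and suppose $\mu=R\eta>0$. Let $A_i^r\subseteq X_i^r$ be the set of $i$th coordinates of $M_r$. The functions that Lemma 5 associates with our $\mu N$ triangles are $f_i=(R\eta)^{-1}\sum_r1_{A_i^r}$, so $f_i\le1/\eta$.

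Identify sets with their indicator functions. By Cauchy–Schwarz and Parseval,
$$|\Lambda(g_1,g_2,g_3)|=\Big|\sum_y\hat g_1(y)\hat g_2(y)\hat g_3(y)\Big|\le\|g_1\|_2\,\|g_2\|_2\,\|\hat g_3\|_\infty,$$
and likewise with the indices permuted. The Fourier coefficients of any two candidates differ by at most $2\xi$, and $\|1_{A_1^r}\|_2=\sqrt\eta$. Replacing one set at a time, we get, for all $r,s,t$,
$$\Lambda(A_1^r,A_2^s,A_3^t)\le\Lambda(A_1^r,X_2^s,X_3^t)\le\Lambda(A_1^r,X_2^r,X_3^r)+4\xi\sqrt\eta\le\eta^4+4\eta^{3.8}.$$
Hence $\Lambda(f_1,f_2,f_3)\le5\eta^{0.8}$. Lemma 9 gives $\mu^{23.3}=O(\eta^{0.26})$. Since $0.26/23.3>0.011$, the claim follows.

Now suppose that the input is a candidate. By maximality, for each pair $\{i,j\}$, fewer than $\eta N$ triangles $e\in\mathcal M$ have both $e_i\notin B$ and $e_j\notin B$. So at least $\eta N$ triangles of $\mathcal M$ have at least two coordinates in $B$. Thus, for some pair $\{i,j\}$ with remaining index $l$, the input $(X_i\cap B,\ X_j\cap B,\ X_l)$ has a matching of size at least $\eta N/3$.

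**Step 5: sample unevenly.** For each of the three pairs, apply Lemma 8 to $(X_i\cap B,\ X_j\cap B,\ X_l)$ with fresh randomness and with
$$q=\Theta\big(\eta^{-C/2-0.0055}\big),\qquad q'=\Theta\big(\eta^{-C/2+0.0055}\big).$$
Determine the three sampled sets, and reject if they contain a triangle. With large enough constants, the pair identified above yields a triangle with probability at least $0.98$.

For the first two sets, points outside $B$ need no query. Each sampled point is uniform in $G$, so the expected number of queries in this step is at most
$$3\big(2q|B|/N+q'\big)=O\big(\eta^{-C/2+0.0055}\big).$$
Stop and accept if the number of queries would exceed $100$ times this bound. This happens with probability at most $0.01$.

The total failure probability is at most $4\cdot0.02+0.01<1/3$. On every input, the number of queries is
$$O\big(\varepsilon^{-4}+\varepsilon^{-6.6}\log(1/\varepsilon)+\varepsilon^{-C/2+0.0055}\big)=O(\varepsilon^{-6.615}),$$
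because $C/2-0.0055=6.6141\ldots$ This proves Theorem 2. $\square$

## 6. Open problems

We have not determined the adaptive exponent for triangles. The constant $6.615$ is not optimized, and Theorem 2 bounds queries only, not running time. For $(p,k)\ne(2,3)$, we do not know whether the nonadaptive lower bound of Theorem 1 is tight.
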